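\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[The Lorentz gas with interfaces]{The Lorentz gas with interfaces: transmission conditions and Fick's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a planar Lorentz gas with finite horizon whose scatterers form different periodic patterns in different regions. We prove that the rescaled trajectory converges to a diffusion with an explicit transmission condition, whatever the microscopic structure of the interfaces. Across a straight interface, this gives a skew Brownian motion. We also derive Fick's law for the stationary current driven by particle reservoirs, at fixed density of scatterers. Along subsequences, both results hold for every configuration with bounded geometry and finite horizon.

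As in the work of Hairer and Manson on diffusions, the transmission condition is dictated by the invariant measure. A Poincar\'e inequality for functions of the future itinerary allows us to use this principle without the Markov property.
\end{abstract}

\maketitle

\section{Introduction}

Let a point particle move at unit speed in the plane, bouncing elastically off a fixed collection $\omega=\{O_i\}$ of compact convex scatterers. Fix $L\ge1$, and call $\omega$ \emph{admissible} if
\begin{itemize}
\item each $\partial O_i$ is $\CC^3$, with curvature satisfying $1/L\le\CK\le L$ and $|\CK'|\le L$;
\item distinct scatterers are at distance at least $1/L$;
\item every segment of length $L$ meets a scatterer.
\end{itemize}
A collision with $O_i$ is a point $(r,\varphi)$ of $M_i=\partial O_i\times[-\frac\pi2,\frac\pi2]$, where $r$ is arclength and $\varphi$ is the angle of the outgoing velocity with the normal. The collision map $T$ on $M=\bigsqcup M_i$ preserves $d\mu=\cos\varphi\,dr\,d\varphi$, and the involution $\iota(r,\varphi)=(r,-\varphi)$ conjugates it to $T^{-1}$. Write $q_i$ for the barycentre of $O_i$, put $X_n(x)=q_i$ if $T^nx\in M_i$, and let $X^\eps(t)=\eps X_{t/\eps^2}$, interpolated linearly.

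When $\omega$ is periodic, $X^\eps$ converges in law to a Brownian motion with a non-degenerate covariance $\Sigma$ \cite{BS81,BSC91}. Our purpose is to find out what happens when several such media are put in contact, and to compute the current that flows through them when they are connected to reservoirs.

Dolgopyat, Sz\'asz and Varj\'u \cite{DSV09} answered a question of Sinai by showing that a modification of a periodic gas in a \emph{bounded} region does not affect the limit. They also obtained reflected and skew limits for a single periodic gas with a wall or a localised force; see also \cite{NS12}. These arguments use fine recurrence estimates for one periodic gas. The literature on general configurations deals with qualitative ergodic properties \cite{Len03,CL26} or with modified dynamics \cite{AL20,DL23}, see the surveys \cite{Sza25,DL26}. A gas made of two different halves was used in \cite{TY12} to discuss how a state-dependent diffusion coefficient should be interpreted, but we know of no limit theorem for such a gas.

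Fick's law has been derived in low-density limits \cite{LS78,BNPP15}. At fixed density, stationary profiles and local equilibrium are known for periodic tubes \cite{DN16} and periodic rectangles \cite{NT21}, for more general injection laws than ours. The local current is a correction of order $\eps$ to local equilibrium, so it cannot be read off from an invariance principle.

The answer can be anticipated by an argument of Hairer and Manson \cite{HM10}, who treated diffusions with a periodic drift on either side of an interface. Suppose that two periodic gases fill the half-planes $\{\pm y_1>0\}$, and let $\lambda_\pm$ be the mass of $\mu$ per unit area in each. The limiting generator $\CL$ should equal $\frac12\Div(\Sigma_\pm\nabla)$ on the two sides, and the invariance of $\mu$ should survive as $\int\lambda\,\CL f\,dy=0$. An integration by parts suggests the matching condition
\begin{equation}\label{e:match}
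\lambda_+(\Sigma_+\nabla f)_1(0^+,y_2)-\lambda_-(\Sigma_-\nabla f)_1(0^-,y_2)=\kappa\,\partial_2f(0,y_2)\;.
\end{equation}
Invariance leaves the constant $\kappa$ free. It represents a drift along the interface, which does occur for diffusions \cite{HM11}, and which time reversal should rule out here. The difficulty is that the particle is deterministic. It crosses the interface a diverging number of times, and it is not clear that the limit is Markov, or that it obeys any local matching condition.

We allow much more general geometries. Let $(\omega^\eps)$ be a family of admissible configurations with a common $L$, and define $X^\eps$ from $\omega^\eps$. The family is \emph{piecewise periodic} if there are disjoint open sets $G_1,G_2,\dots$ covering almost all of $\R^2$, and periodic admissible configurations $\omega_1,\omega_2,\dots$, with the following property. For each compact $K\subset G_k$ and all small $\eps$, the scatterers of $\omega^\eps$ meeting $K/\eps$ are those of $\omega_k$. No relation between the period lattices is assumed, and nothing but admissibility is required near the interfaces. Let $\Sigma_k$ be the covariance of $\omega_k$, let $\lambda_k$ be twice its perimeter per unit area, and set
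\begin{equation}\label{e:coef}
\lambda=\lambda_k\;,\qquad A=\tfrac12\lambda_k\Sigma_k\qquad\text{on }G_k\;.
\end{equation}

For any measurable $\lambda$ and symmetric $A$ that are bounded above and below, let $Y$ be the diffusion associated with the form $\int A\nabla f\cdot\nabla f\,dy$ on $H^1(\R^2)\subset L^2(\lambda\,dy)$. Its generator is $\CL=\lambda^{-1}\Div(A\nabla)$. It is a conservative Feller process with continuous paths and two-sided Gaussian bounds \cite{SC92}. We say that probability measures $\nu^\eps$ are \emph{located at $y$} if $\nu^\eps$ is carried by a single $M_i$, with $\eps q_i\to y$, and has a density with respect to $\mu$ that is Lipschitz uniformly in $\eps$.

\begin{thm}\label{t:main}
Let $(\omega^\eps)$ be piecewise periodic. For initial laws located at $y\in\R^2$, the process $X^\eps$ converges in law in $\CC([0,\infty),\R^2)$ to the diffusion $Y$ with coefficients \eqref{e:coef}, started at $y$.
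\end{thm}

Now let $\Omega$ be a bounded Lipschitz domain or a strip, and let $g\ge0$ be bounded and continuous on $\R^2$. Each scatterer with $\eps q_i\notin\Omega$ becomes a reservoir: it absorbs the particles that hit it and emits new ones with intensity $g(\eps q_i)\,d\mu\,dt$. Starting from an empty system, the intensity of outgoing particles increases to $F^\eps\,d\mu\,dt$. Here $F^\eps=g(\eps X_{-n})$ for the smallest $n\ge0$ with $\eps X_{-n}\notin\Omega$, and $F^\eps=0$ if there is no such $n$. The net number of particles going from $O_i$ to $O_j$ per unit time, and the macroscopic current, are
\begin{equation}\label{e:current}
\CJ_{ij}=\int_{M_i\cap T^{-1}M_j}\!\!F^\eps d\mu-\int_{M_j\cap T^{-1}M_i}\!\!F^\eps d\mu\;,\qquad
J^\eps=\frac\eps2\sum_{i,j}\CJ_{ij}\,(q_j-q_i)\,\delta_{\eps q_i}\;.
\end{equation}

\begin{thm}[Fick's law]\label{t:fick}
Let $(\omega^\eps)$ be piecewise periodic, and let $u\in\CC(\bar\Omega)$ be the bounded weak solution of $\Div(A\nabla u)=0$ in $\Omega$ with $u=g$ on $\partial\Omega$. Then $\nu^\eps(F^\eps)\to u(y)$ whenever $\nu^\eps$ is located at $y\in\Omega$, and
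\[
J^\eps\to-A\nabla u\,dy\qquad\text{vaguely in }\Omega\;.
\]
\end{thm}

Periodicity serves only to identify the coefficients.

\begin{thm}\label{t:all}
Let $(\omega^\eps)$ be any family of admissible configurations. Every sequence $\eps\to0$ has a subsequence along which the conclusions of Theorems~\ref{t:main} and~\ref{t:fick} hold, for some measurable $\lambda$ and symmetric $A$. These are bounded above and below by positive constants depending only on $L$.
\end{thm}

\begin{remark}
For two half-planes we obtain \eqref{e:match} with $\kappa=0$. Put $C_\pm^2=(\Sigma_\pm)_{11}$. The first component of $Y$ is then the rescaled skew Brownian motion $B_{C_\pm,p}$ of \cite{HM10}, with
\[
p=\frac{\lambda_+C_+}{\lambda_+C_++\lambda_-C_-}\;.
\]
In contrast with the diffusions studied there, the arrangement of the interface has no influence on $p$.
\end{remark}

\begin{remark}
If $\bar\tau_k$ is the mean free path of $\omega_k$, the particle density in $G_k$ is $n=\lambda_k\bar\tau_ku$, and the current takes the familiar form $-(\Sigma_k/2\bar\tau_k)\nabla n$. Subsequences cannot be avoided in Theorem~\ref{t:all}, as one sees by filling the annuli $k!<|q|<(k+1)!$ alternately with two periodic gases. We do not treat infinite horizon or higher dimensions.
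\end{remark}

The proof in \cite{HM10} uses corrected test functions and the framework of \cite{FW93}. We have neither an explicit corrector at the interface nor a strong Markov property. We therefore use resolvents of $T$ as corrected test functions, and exploit the invariance of $\mu$ \emph{before} passing to the limit, as an exact conservation law.

Section~\ref{s:poincare} contains the dynamical estimate that makes this possible. In Section~\ref{s:compact} we combine it with the conservation law to obtain compactness of densities and currents. Section~\ref{s:conv} proves convergence along subsequences, and Section~\ref{s:unique} identifies the coefficients.

\section{Proving a Poincar\'e inequality}\label{s:poincare}

The constants $C,c>0$ and $\theta\in(0,1)$ depend only on $L$, unless a subscript says otherwise, and may change from line to line. Put $\br{i,j}=1+|q_i-q_j|$, so that $\br{i,k}\le\br{i,j}\br{j,k}$. We have $|X_{n+1}-X_n|\le C$, and a disc of radius $n\ge1$ contains at most $Cn^2$ barycentres.

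We first recall some notions from \cite{CM06}. Let $S$ be the union of $\partial M$ and the lines $|\varphi|=\frac\pi2-k^{-2}$, $k\ge k_0$. An \emph{$n$-cell} is a connected component of $\{x: x,Tx,\dots,T^nx\notin S\}$. An \emph{unstable curve} is a curve in a $0$-cell with slope $d\varphi/dr\in[1/L,2L]$, and a \emph{stable curve} is the image of one under $\iota$. These curves have bounded length, and the two families are uniformly transversal.

A \emph{standard pair} $\ell=(W,\rho)$ consists of an unstable curve $W$ with $K_0$-Lipschitz slope and a probability density $\rho$ on $W$ such that $\log\rho$ is $\frac13$-H\"older with constant $K_1$. We regard $\ell$ as a probability measure. Let $\xi_n$ be the partition of $W$ into the connected components of its intersections with the $n$-cells. Denote by $W_n(x)$ the image under $T^n$ of the element containing $x$, and by $\ell_n(x)$ the normalised image measure on it.

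Finally, $W^s(x)$ is the maximal stable curve through $x$ that lies in a single $n$-cell for every $n$. Let $d^s(x)$ be the distance from $x$ to its nearer end, with $d^s(x)=0$ if there is no such curve. Put $W^u(x)=\iota W^s(\iota x)$ and $d^u=d^s\circ\iota$.

\begin{thm}[see \cite{CM06}]\label{t:std}
There are $k_0,K_0,K_1,n_0,\delta_0$, depending only on $L$, for which the following statements hold for all standard pairs.
\begin{enumerate}
\item[(a)] The map $T^n$ expands unstable curves by a factor of at least $c\theta^{-n}$, and $\ell_n$ is a standard pair for $n\ge n_0$.
\item[(b)] One has $\ell(|W_n|<t)\le Ct(1+\theta^n/|W|)$.
\item[(c)] One has $TW^s(x)\subset W^s(Tx)$. The set $\{d^s<t\}$ has length at most $Ct$ in $W$, and $\mu$-measure at most $Ct$ in each $M_i$. The curves $W^u(x)$ form a measurable partition, and the conditional measures $\ell^x$ of $\mu$ on them are standard pairs.
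\item[(d)] Given two pairs, let $W_*=\{x\in W:W^s(x)\cap W'\ne\emptyset\}$. The holonomy $h\colon W_*\to W'$ along stable manifolds has a Jacobian $h'$, and $|\log h'(x)|\le C(\gamma+d(x,hx)^{1/3})$, where $\gamma$ is the angle between the tangents at $x$ and $hx$. The oscillation of $\log h'$ in an $n$-cell is at most $C\theta^n$.
\item[(e)] An unstable curve of length at most $\delta_0$ with both ends in an $n$-cell $Q$ is contained in $Q$. The same holds for stable curves and $T^nQ$.
\end{enumerate}
\end{thm}

Items (a)--(d) are the hyperbolicity and distortion estimates, the growth lemma, the bounds on the size of invariant manifolds, and absolute continuity \cite[Chapters~4 and~5]{CM06}. They are stated there for compact tables. Their proofs iterate bounds on a single collision and use neither recurrence nor mixing, so they apply to our tables; compare \cite[Section~3]{Len03}. That those bounds depend only on $L$ is verified in \cite[Section~6.1]{DZ13}; see also \cite[Section~3.1]{DL23} and \cite{SYZ13}.

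Item (e) is a form of the continuation property \cite[Section~4.9]{CM06}: every curve of $T^{-k}S$, $1\le k\le n$, extends within $\bigcup_{m\le n}T^{-m}S$ to a decreasing curve joining the two boundaries of $M_i$. In the universal cover, such a curve separates the ends of any unstable curve that it crosses. Passing to the cover is harmless, because for $n\ge1$ the cell $Q$ is mapped to a single scatterer and so misses a vertical band of width greater than $\delta_0$. The statement for stable curves follows since $\iota T^nQ$ is an $n$-cell.

Let $\CF_0$ be the $\sigma$-algebra of the partition $\{W^u(x)\}$, and let $\E_n$ be the conditional expectation under $\mu$ given $\CF_n=T^{-n}\CF_0$. These $\sigma$-algebras increase, and $\E_n=\ell^x(\,\cdot\,|\xi_n)$ on $W^u(x)$.

An \emph{itinerary function} is a bounded Borel function $U$ of $(X_0,X_1,\dots)$. It is constant on each $W^s(x)$. Write $\hat U=\E_0U$, let $U_i$ be the $\mu$-average of $U$ over $M_i$, and set
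\begin{gather*}
e_i=\|\hat U\circ T-\hat U\|_{L^2(M_i)}\;,\qquad s_i=\sup_{M_i}|U\circ T-U|\;,\\
Z_i=\sup_j\,\br{i,j}^{-3}(e_j+s_j)\;.
\end{gather*}
The goal of this section is to show that $Z_i$ controls the variation of $U$ near $O_i$.

\begin{thm}\label{t:poincare}
For every itinerary function $U$, every standard pair $\ell$ in $M_i$, and every $j$,
\[
|\ell(U)-U_i|\le CZ_i\log^4(2+1/|W|)\;,\qquad |U_j-U_i|\le CZ_i\br{i,j}^4\;.
\]
In particular, $\|\hat U-U_i\|_{L^2(M_i)}\le CZ_i$.
\end{thm}

The proof is a version of Hopf's argument, made uniform by compactness. It needs three lemmas. The first is in the spirit of the coupling construction of \cite[Chapter~7]{CM06}. Given $\vartheta\in(0,1)$, call a function $a$ on $W$ \emph{$K$-regular} if $|a|\le K$ and $\|a-\ell(a|\xi_n)\|_{L^2(\ell)}\le K\vartheta^n$ for all $n$.

\begin{lem}\label{l:match}
One can fix $\vartheta=\vartheta(L)$ so that the following holds. If $\ell,\ell'$ are standard pairs with lengths in $[\delta,\delta_0]$, then
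\[
a=1_{W_*}\,(\rho'\circ h)\,h'/\rho\qquad\text{and}\qquad a'=1_{hW_*}
\]
are $C_\delta$-regular, and $\ell(aU)=\ell'(a'U)$ for every itinerary function $U$.
\end{lem}

\begin{proof}
By (a) and (e), a stable manifold meets each of the two curves at most once. The identity is then a change of variables, and (d) gives $a\le C_\delta$.

Let $m$ be large, and let $I\in\xi_{2m}$ contain a point $x$ of $W_*$. Let $Q$ be the $m$-cell of $x$. By (e), the sets $V=W\cap Q$ and $V'=W'\cap Q$ are arcs, and $hx\in V'$. For every $y\in I$, (a) shows that $T^my$ is within $t=C\theta^m$ of the point $T^mhx$ of $T^mV'$.

Suppose that $d^s(T^my)\ge Kt$ and that $T^my$ is at distance at least $Kt$ from the ends of $T^mV'$, where $K=K(L)$ is large. By transversality, an arc of $W^s(T^my)$ of length at most $Kt\le\delta_0$ joins $T^my$ to $T^mV'$. By (e) this arc lies in $T^mQ$. Its preimage is therefore part of $W^s(y)$, and so $y\in W_*$.

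By (c), the points violating one of these two conditions occupy a length at most $Ct$ in $T^mV$. Now (b) gives
\begin{equation}\label{e:moment}
\ell\bigl(|W_m|^{-1/2}\bigr)\le C(1+\theta^m/|W|)^{1/2}\;.
\end{equation}
Hence the union of the elements of $\xi_{2m}$ that meet $W_*$ exceeds $W_*$ by a set of measure at most $C\ell(1\wedge t/|W_m|)\le C_\delta t^{1/2}$.

Moreover, $I\cap W_*$ and its image under $h$ lie in one $2m$-cell, so both have diameter at most $C\theta^{2m}$. By (d), the oscillation of $a$ on $I\cap W_*$ is thus exponentially small in $m$. This proves the claim for $a$. For $a'$, exchange the two curves.
\end{proof}

We next introduce a length-weighted seminorm, similar to the norms of \cite{DZ13}:
\[
N_i=\sup\bigl\{|W|^{1/4}|\ell(U)-U_i|:\ \ell\text{ a standard pair in }M_i\bigr\}\;.
\]
By (c), we have $\|\hat U-U_i\|_{L^2(M_i)}\le CN_i$.

\begin{lem}\label{l:apriori}
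Suppose that $U_o=0$ and $N_j+e_j+s_j\le3\br{o,j}^3$ for all $j$. Then $|U_j|\le C\br{o,j}^4$, and every standard pair in $M_o$ satisfies $|\ell(U)|\le C\log^4(2+1/|W|)$. If $|W|\ge\delta$ and $a$ is $K$-regular, then
\begin{equation}\label{e:weight}
|\ell(aU)|\le C_{\delta,K}\,\|a\|_{L^2(\ell)}^{1/2}\;.
\end{equation}
\end{lem}

\begin{proof}
Consider the shortest segment between $O_j$ and $O_k$, of length $d$. If no other scatterer comes within $1/(4L)$ of it, then $\mu(M_j\cap T^{-1}M_k)\ge c_d$. On this set,
\[
U_k-U_j=(\hat U\circ T-\hat U)-(\hat U-U_k)\circ T+(\hat U-U_j)\;,
\]
so that $|U_k-U_j|\le C_d(e_j+N_j+N_k)$. If some other scatterer does come that close, it is within $d-1/(2L)$ of both $O_j$ and $O_k$. By induction, scatterers at bounded distance are joined by a bounded number of links of the first kind. Chaining along the segment $[q_o,q_j]$ gives the bound on $U_j$.

For $n\ge n_0$, we now have $\ell(U|\xi_n)=\ell_n(U)+O(n^4)$ and $|\ell_n(U)|\le Cn^4|W_n|^{-1/4}$. By \eqref{e:moment},
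\[
\|\ell(U|\xi_n)\|_{L^2(\ell)}\le Cn^4(1+\theta^n/|W|)^{1/4}\;.
\]
Taking $n$ of order $\log(2+1/|W|)$ gives the bound on $\ell(U)$. With $a_n=\ell(a|\xi_n)$, write
\[
\ell(aU)=\ell\bigl(a_{n_0}\,\ell(U|\xi_{n_0})\bigr)+\sum_{n\ge n_0}\ell\bigl((a_{n+1}-a_n)\,\ell(U|\xi_{n+1})\bigr)\;.
\]
Since $\|a_{n+1}-a_n\|_{L^2(\ell)}\le\|a\|_{L^2(\ell)}\wedge K\vartheta^n$, this gives \eqref{e:weight}.
\end{proof}

The last lemma takes the place of the local ergodic theorem.

\begin{lem}\label{l:bv}
Consider a configuration that is admissible except that its boundaries are only $\CC^2$. Let $f$ be bounded and locally of bounded variation in the interior of $M$. If $f\circ T=f$ almost everywhere and $\sup_j\int_{M_j}\cos\varphi\,d|Df|<\infty$, then $f$ is constant on each $M_j$.
\end{lem}

\begin{proof}
Let $v=(v_r,v_\varphi)$ be a unit vector field perpendicular to $Df/|Df|$, and let $\Gamma=\{v_rv_\varphi\ge0\}$. In each $M_j$, the set $T^{-1}\partial M$ lies in finitely many $\CC^1$ curves of strictly negative slope. The restriction of $Df$ to a $\CC^1$ curve is normal to it \cite[Theorem~3.77]{AFP00}, so $|Df|(\Gamma\cap T^{-1}\partial M)=0$.

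Away from $T^{-1}\partial M$, the map $T$ is an injective local $\CC^1$ diffeomorphism preserving $f$. Therefore, for Borel sets $B$ avoiding $T^{-1}\partial M$,
\[
\int_{TB}\Psi(x,v)\,d|Df|=\int_B\Psi(Tx,DT\,v)\,d|Df|
\]
whenever $\Psi\ge0$ is even and $1$-homogeneous in its second argument. This is the change of variables for the vector measure $v\,|Df|$, which follows from the smooth case by approximation.

Write $\tau$ for the free path and $Tx=(r_1,\varphi_1)$. The four entries of $DT$ have the same sign, and $\cos\varphi_1|dr_1|=|(\tau\CK+\cos\varphi)\,dr+\tau\,d\varphi|$, see \cite[Section~2.11]{CM06}. So for $B\subset\Gamma$ we have $TB\subset\Gamma$ up to a $|Df|$-null set, and the measure $m=\cos\varphi\,|v_r|\,|Df|$ satisfies
\begin{align*}
m(TB)&=\int_B\bigl((\tau\CK+\cos\varphi)|v_r|+\tau|v_\varphi|\bigr)\,d|Df|\\
&\ge\max\bigl\{(1+L^{-2})\,m(B),\ L^{-2}|Df|(B)\bigr\}\;.
\end{align*}
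If $|Df|(\Gamma\cap M_j)>0$, it follows that $m(T^n(\Gamma\cap M_j))$ grows exponentially. But this set meets only $O(n^2)$ of the $M_k$, and $\sup_km(M_k)<\infty$. Hence $|Df|(\Gamma)=0$. The same argument for $f\circ\iota$ handles the complement of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:poincare}]
We show that there is $\eta=\eta(L)\in(0,1)$ for which no configuration, itinerary function and index $o$ can satisfy
\begin{equation}\label{e:absurd}
U_o=0\;,\quad N_o=1\;,\qquad N_j\le2\br{o,j}^3\;,\quad e_j+s_j\le\eta\br{o,j}^3\quad\text{for all }j\;.
\end{equation}
To see that this suffices, fix $i$ and let $\mathcal N=\sup_j\br{i,j}^{-3}N_j$, which is finite. If $\mathcal N>0$, choose $o$ with $N_o\ge\frac12\mathcal N\br{i,o}^3$. Then $N_j\le2N_o\br{o,j}^3$ for all $j$. Since $(U-U_o)/N_o$ violates \eqref{e:absurd}, there is $j$ with
\[
e_j+s_j>\eta N_o\br{o,j}^3\ge\tfrac12\eta\,\mathcal N\br{i,j}^3\;.
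\]
Thus $N_i\le CZ_i$ for all $i$. As $Z_j\le Z_i\br{i,j}^3$, the theorem follows from Lemma~\ref{l:apriori}. Assume from now on that \eqref{e:absurd} holds.

\smallskip\noindent\emph{Step 1: $\hat U$ is not small on $M_o$.}
Some standard pair in $M_o$ has $|W|^{1/4}|\ell(U)|\ge\frac12$, and by Lemma~\ref{l:apriori} its length is bounded below. After subdividing it, we get a pair with $\delta\le|W|\le\delta_0$ and $|\ell(U)|\ge c$, where $\delta=\delta(L)$.

Let $\ell'$ be the translate of $\ell$ by $(t,0)$, which is again standard, and let $a,a'$ be as in Lemma~\ref{l:match}. By (c) and transversality, all points of $W$ outside a set of length $Ct$ belong to $W_*$ and satisfy $d(x,hx)\le Ct$. At these points $a=1+O(t^{1/3})$ by (d). Since $\ell'(1-a')=\ell(1-a)$, both $1-a$ and $1-a'$ tend to zero in $L^2$ as $t\to0$, at a rate depending only on $L$. By \eqref{e:weight}, so does
\[
\ell(U)-\ell'(U)=\ell((1-a)U)-\ell'((1-a')U)\;.
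\]

Averaging $\ell'$ over $t\in[0,t_0]$, with $t_0=t_0(L)$ small, we obtain a probability measure $\psi\,d\mu$ with $|\int\psi U\,d\mu|\ge c$. We have $\cos\varphi\ge c$ on $W$, because $W$ has length at least $\delta$ and lies in a $0$-cell. So $\psi$ is bounded and uniformly H\"older on a curvilinear parallelogram, and vanishes outside it. The atoms of $\CF_n$ have exponentially small diameter, whence $\|\psi-\E_n\psi\|_{L^2}\le C\theta^n$.

Put $\Delta_n=\E_{n+1}U-\E_nU$. Since $\E_nU=\hat U\circ T^n+\E_n(U-U\circ T^n)$, the invariance of $\mu$ and \eqref{e:absurd} give
\begin{equation}\label{e:Delta}
\|\Delta_n\|_{L^2(M_j)}\le C\eta\,(\br{o,j}+n)^4\;.
\end{equation}
Consequently $\int\psi(U-\hat U)\,d\mu=\sum_n\int(\psi-\E_n\psi)\Delta_n\,d\mu=O(\eta)$. For small $\eta$ we conclude that
\begin{equation}\label{e:notsmall}
\|\hat U\|_{L^1(M_o)}\ge c\;,\qquad\|\hat U\|_{L^2(M_o)}\le C\;,\qquad\int_{M_o}\hat U\,d\mu=0\;.
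\end{equation}

\smallskip\noindent\emph{Step 2: $\hat U$ takes close values at most pairs of close points.}
Fix $K=K(L)$ large, and let $t>0$ be small. Call $x$ \emph{good} if $d^u(x)>Kt$ and if $d^s>Kt$ on at least half of the arc of $W^u(x)$ of radius $t$ about $x$. By (c) and Markov's inequality on each unstable manifold, the points of $M_j$ that are not good have measure at most $Ct$.

Let $x,y$ be good, with $|x-y|\le t$. Take the arc of radius $t$ about $x$ in $W^u(x)$, and the arc of radius $Kt$ about $y$ in $W^u(y)$. The stable manifold of any point of the first arc with $d^s>Kt$ meets the second. Apply Lemma~\ref{l:match} to these arcs and extend the resulting functions by zero; the endpoints affect at most two elements of each $\xi_n$. After normalisation, we get $C_t$-regular functions $a$ on $W^u(x)$ and $a'$ on $W^u(y)$ with
\[
\ell^x(aU)=\ell^y(a'U)\;,\qquad\ell^x(a)=\ell^y(a')=1\;.
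\]
Expanding in martingale differences gives
\[
|\ell^x(aU)-\hat U(x)|\le C_tH(x)\;,\qquad H(x)=\sum_{n\ge0}\vartheta^n\|\Delta_n\|_{L^2(\ell^x)}\;,
\]
and likewise for $y$. Hence $|\hat U(x)-\hat U(y)|\le C_t(H(x)+H(y))$. By \eqref{e:Delta}, the bounded function $f=\arctan\hat U$ therefore satisfies
\begin{multline}\label{e:bbm}
\iint_{x,y\in M_j,\ |x-y|\le t}|f(x)-f(y)|\,\bigl(\cos\varphi(x)\wedge\cos\varphi(y)\bigr)\,dx\,dy\\
\le Ct^3+C_t\,\eta\br{o,j}^4\;.
\end{multline}

\smallskip\noindent\emph{Step 3: passing to the limit.}
Suppose that \eqref{e:absurd} holds along a sequence $\eta_k\to0$. Translate so that $q_o=0$. Along a subsequence, the configurations converge locally in $\CC^2$ to one to which Lemma~\ref{l:bv} applies. Identify the corresponding phase spaces by proportional arclength. The collision maps $T_k$ then converge to the limiting map $T$ away from $T^{-1}\partial M$.

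Let $\chi_t$ be a mollifier at scale $t$, and argue as in \cite{BBM01}. On compact subsets of the interior of $M_j$, \eqref{e:bbm} gives $\limsup_k\|f_k-f_k*\chi_t\|_{L^1}=O(t)$. A further subsequence thus converges in every $L^1(M_j)$ to some $f$, which satisfies \eqref{e:bbm} with $\eta=0$. Since
\[
|\nabla(f*\chi_t)(x)|\le Ct^{-3}\int_{|y-x|\le t}|f(y)-f(x)|\,dy\;,
\]
letting $t\to0$ gives $\int_{M_j}\cos\varphi\,d|Df|\le C$ for all $j$.

Next, $\|f_k\circ T_k-f_k\|_{L^2(M_j)}\le e_j\to0$. The maps $T_k$ preserve measure and converge almost everywhere, so approximating $f$ by continuous functions shows that $f\circ T=f$. By Lemma~\ref{l:bv}, $f$ is constant on $M_o$. Together with the last two properties in \eqref{e:notsmall}, this forces $\hat U\to0$ in $L^1(M_o)$, which contradicts the first.
\end{proof}

\section{Proving compactness}\label{s:compact}

For a bounded function $F$ on $M$, put
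\[
\CJ_{ij}(F)=\int_{M_i\cap TM_j}F\,d\mu-\int_{M_j\cap TM_i}F\,d\mu\;.
\]
This vanishes unless $\br{i,j}\le C$. The invariance of $\mu$ gives $\sum_j\CJ_{ij}(F)=\int_{M_i}(F-F\circ T)\,d\mu$. For finitely supported $(\eta_i)$, we obtain the conservation law
\begin{equation}\label{e:cons}
\sum_i\eta_i\int_{M_i}(F-F\circ T)\,d\mu=\frac12\sum_{i,j}(\eta_i-\eta_j)\,\CJ_{ij}(F)\;.
\end{equation}
Time reversal gives $\CJ_{ij}(1)=0$. The sets $M_i\cap TM_j$ belong to $\CF_0$, so Theorem~\ref{t:poincare} shows that every itinerary function satisfies
\begin{equation}\label{e:flux}
|\CJ_{ij}(U)|=|\CJ_{ij}(\hat U-U_i)|\le CZ_i\;,\qquad|\CJ_{ij}((\hat U-U_i)^2)|\le CZ_i^2\;.
\end{equation}

Let $U=U^\eps$ be itinerary functions for the configurations $\omega^\eps$. We call this family \emph{tame} in an open set $\Omega$ if it is uniformly bounded and $s_i=O(\eps^2)$ uniformly over $\eps q_i\in\Omega$. Define $J^\eps$ by the second formula in \eqref{e:current}, with $\CJ_{ij}=\CJ_{ij}(U)$. Set $u^\eps(y)=\sum_i\chi_i(y/\eps)U_i$, where $(\chi_i)$ is a uniformly Lipschitz partition of unity with $\chi_i$ supported within distance $C$ of $q_i$. Within distance $O(\eps)$ of $\eps q_i$, Theorem~\ref{t:poincare} gives
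\begin{equation}\label{e:interp}
|u^\eps-U_i|+\eps|\nabla u^\eps|\le CZ_i\;.
\end{equation}

\begin{thm}\label{t:compact}
There is $\alpha>0$ such that the following holds for every family that is tame in $\Omega$.
\begin{enumerate}
\item[(i)] On any set at positive distance from $\R^2\setminus\Omega$, the functions $u^\eps$ are uniformly $\alpha$-H\"older and $Z_i=O(\eps^\alpha)$.
\item[(ii)] Every sequence $\eps\to0$ has a subsequence along which $u^\eps\to u\in H^1_{\rm loc}(\Omega)$ locally uniformly and $J^\eps\to J\in L^2_{\rm loc}(\Omega)$ vaguely. Moreover, $\Div J$ is bounded and is the vague limit of $\sum_i\delta_{\eps q_i}\int_{M_i}(U-U\circ T)\,d\mu$.
\item[(iii)] With a constant depending only on $L$, every such limit satisfies
\begin{equation}\label{e:cone}
|\nabla u|^2+|J|^2\le-C\,J\cdot\nabla u\qquad\text{a.e.\ in }\Omega\;.
\end{equation}
\end{enumerate}
\end{thm}

\begin{proof}
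Constants $C'$ may also depend on the tameness bounds, on cut-off functions, and on the distance to $\R^2\setminus\Omega$. For $b\in\R$ and $F=(\hat U-b)^2$, we have
\[
(\hat U\circ T-\hat U)^2=F\circ T-F+2(\hat U-b)(\hat U-\hat U\circ T)\;.
\]
Moreover $\E_0(\hat U\circ T)=\E_0(U\circ T)$, and $\CJ_{ij}(F)=2(U_i-b)\CJ_{ij}(U)+O(Z_i^2)$ by \eqref{e:flux}. So \eqref{e:cons} gives the energy identity
\begin{equation}\label{e:energy}
\begin{split}
\sum_i\eta_ie_i^2={}&\sum_{\br{i,j}\le C}(\eta_j-\eta_i)\bigl((U_i-b)\CJ_{ij}(U)+O(Z_i^2)\bigr)\\
&+2\sum_i\eta_i\int_{M_i}(\hat U-b)(U-U\circ T)\,d\mu\;.
\end{split}
\end{equation}
We use it three times, together with the bounds $e_j+s_j\le C'$ and
\begin{equation}\label{e:Zsum}
Z_i^2\le2\sum_j\br{i,j}^{-6}(e_j^2+s_j^2)\;.
\end{equation}

\smallskip\noindent\emph{Step 1: the energy is locally bounded.}
Take $b=0$ and $\eta_i=\zeta_i^2$, where $\zeta_i=\zeta(\eps q_i)$ and $0\le\zeta\in\CC_c^\infty(\Omega)$. Only $O(\eps^{-2})$ terms contribute, and $|\eta_j-\eta_i|\le C'\eps(\zeta_i+\eps)$. Since $Z_i\le C'$, the Cauchy--Schwarz inequality gives
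\[
\sum_i\zeta_i^2e_i^2\le C'\Bigl(\sum_i\zeta_i^2Z_i^2\Bigr)^{1/2}+C'\;.
\]
Conversely, \eqref{e:Zsum} and the inequality $\zeta_i^2\le2\zeta_j^2+C'\eps^2\br{i,j}^2$, used for the $O(\eps^{-2})$ indices with $\zeta_i\ne0$, give $\sum\zeta_i^2Z_i^2\le C\sum\zeta_i^2e_i^2+C'$. Hence $\sum\zeta_i^2Z_i^2\le C'$.

\smallskip\noindent\emph{Step 2: H\"older continuity.}
We use Widman's hole-filling argument \cite{Wid71}. Let $B(\eps q,2\delta)\subset\Omega$, put $R=\delta/\eps$, and let $\Phi(\varrho)=\sum_{|q_i-q|\le\varrho}e_i^2$. By Step~1, $\Phi(R)\le C'$.

Let $\sqrt R\le\varrho\le R/6$, let $I$ be a set of scatterers with barycentres in $\bar B(q,5\varrho)$, and let $I^+$ consist of those with barycentre within $\varrho$ of a barycentre from $I$. Then
\begin{equation}\label{e:tail}
\sum_{i\in I}Z_i^2\le C\sum_{j\in I^+}e_j^2+C'R^{-2}\;.
\end{equation}
Indeed, fix $i\in I$ in \eqref{e:Zsum}. The indices $j$ outside $B(q,R)$ contribute at most $C'R^{-4}$, and so do the terms $s_j$ inside it. The remaining terms with $j\notin I^+$ contribute at most $C'\varrho^{-6}$. There are at most $C\varrho^2$ indices in $I$.

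In \eqref{e:energy}, take a cut-off $\eta$ equal to $1$ on $B(q,3\varrho)$ and to $0$ outside $B(q,4\varrho)$, with gradient at most $C/\varrho$. Let $b$ be the average of $u^\eps(\eps\,\cdot)$ over the annulus with centre $q$ and radii $\frac52\varrho$ and $\frac92\varrho$. By \eqref{e:flux}, \eqref{e:interp} and the usual Poincar\'e inequality on this annulus, the first sum on the right is at most $C\sum_IZ_i^2$, where $I=\{i:2\varrho<|q_i-q|\le5\varrho\}$. The second is at most $C'(\varrho/R)^2$. So \eqref{e:tail} yields
\[
\Phi(\varrho)\le C\bigl(\Phi(6\varrho)-\Phi(\varrho)\bigr)+C'(\varrho/R)^2\;.
\]

Add $C\Phi(\varrho)$ to both sides, iterate, and use \eqref{e:tail} once more. This gives $\alpha\in(0,\frac12)$ such that
\[
\sum_{|q_i-q|\le\varrho}Z_i^2\le C'(\varrho/R)^{4\alpha}\;,\qquad\sqrt R\le\varrho\le R/6\;.
\]
The choice $\varrho=\sqrt R$ shows that $Z_i\le C'\eps^\alpha$. Distinguishing the ranges $t\le\eps$, $\eps\le t\le\sqrt\eps$ and $t\ge\sqrt\eps$, we obtain from \eqref{e:interp} that $\int_{B(\eps q,t)}|\nabla u^\eps|^2\le C't^{2\alpha}$ for all $t\le\delta/12$. Morrey's lemma now gives (i).

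\smallskip\noindent\emph{Step 3: the limit.}
By Step~1 and \eqref{e:flux}, the measures $J^\eps$ and $\sum e_i^2\delta_{\eps q_i}$ have locally bounded mass. Pass to a subsequence along which they converge to $J$ and $\mathfrak m$, and $u^\eps\to u$. From \eqref{e:flux}, \eqref{e:interp}, \eqref{e:tail} and the Cauchy--Schwarz inequality, we see that $\nabla u$ and $J$ are locally square integrable, and that for small discs
\begin{equation}\label{e:lsc}
\int_{B(y,t)}\bigl(|\nabla u|^2+|J|^2\bigr)\le C\,\mathfrak m(B(y,3t))\;.
\end{equation}

Take $\eta_i=\eta(\eps q_i)$ with $\eta\in\CC_c^\infty(\Omega)$. Replacing $\eta_j-\eta_i$ by $\eps\nabla\eta(\eps q_i)\cdot(q_j-q_i)$ in \eqref{e:cons} or \eqref{e:energy} costs $O(\eps^2\sum Z_i)=O(\eps)$. Thus \eqref{e:cons} with $F=U$ gives the description of $\Div J$, which is bounded by tameness.

In \eqref{e:energy} with $b=0$, the terms $O(Z_i^2)$ also contribute $O(\eps)$, as does replacing $\hat U$ by $U_i$ in the last sum. Since $u^\eps$ converges uniformly on the support of $\eta$, we obtain
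\[
\int\eta\,d\mathfrak m=2\int u\,\nabla\eta\cdot J+2\int\eta u\Div J=-2\int\eta\,J\cdot\nabla u\;.
\]
Inserting this into \eqref{e:lsc} and letting $t\to0$ at Lebesgue points proves \eqref{e:cone}.
\end{proof}

\section{Convergence of the laws}\label{s:conv}

We now turn \eqref{e:cone} into a linear relation between current and gradient, following the compactness argument for $H$-convergence of Murat and Tartar \cite{MT97}. The family $(\omega^\eps)$ is still arbitrary.

\begin{thm}\label{t:conv}
Every sequence $\eps\to0$ has a subsequence along which $\eps^2\sum\mu(M_i)\delta_{\eps q_i}\to\lambda\,dy$, with $c\le\lambda\le C$, and for which there is a measurable matrix field $A$ with the following properties.
\begin{enumerate}
\item[(i)] Every limit point $(u,J)$ of every tame family satisfies $J=-A\nabla u$. This determines $A$, and $|v|^2+|Av|^2\le C\,v\cdot Av$ for all $v\in\R^2$.
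\item[(ii)] The antisymmetric part of $A$ is constant.
\item[(iii)] For initial laws located at $y$, the process $X^\eps$ converges in law to the diffusion $Y$ associated with $\lambda$ and the symmetric part of $A$, started at $y$.
\end{enumerate}
\end{thm}

\begin{proof}
The existence of $\lambda$ and its bounds follow from admissibility. Fix a countable set of non-negative functions $\phi\in\CC_c^\infty(\R^2)$ whose span is dense in both $\CC_0(\R^2)$ and $H^1(\R^2)$. For such $\phi$ and for integers $\beta\ge1$, put
\begin{equation}\label{e:res}
U=(1-z)\sum_{n\ge0}z^n\phi(\eps X_n)\;,\qquad z=(1+\beta\eps^2)^{-1}\;.
\end{equation}
Then $U-U\circ T=\beta\eps^2(\phi(\eps X_0)-U)$, so these families are tame in $\R^2$. Choose a subsequence along which all of them converge. By Theorem~\ref{t:compact}, their limits satisfy
\begin{equation}\label{e:limres}
\Div J=\beta\lambda(\phi-u)\;.
\end{equation}

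We have $u\in L^2$, because $\|U\|_{L^2(\mu)}\le\|\phi(\eps X_0)\|_{L^2(\mu)}$. Testing \eqref{e:limres} against $\zeta^2u$ for large cut-offs $\zeta$, and using \eqref{e:cone}, we find that $\nabla u$ and $J$ belong to $L^2$. Testing against $u-\phi$ then gives
\[
\beta\int\lambda(u-\phi)^2-\int J\cdot\nabla u=-\int J\cdot\nabla\phi\;.
\]
By \eqref{e:cone}, it follows that $u\to\phi$ weakly in $H^1$ as $\beta\to\infty$.

\smallskip\noindent\emph{Proof of (i).}
Let $V_y\subset\R^2\times\R^2$ be the span of the countably many vectors $(\nabla u(y),J(y))$. Rational linear combinations of tame families are tame. So, for almost every $y$, all $(v,w)\in V_y$ satisfy $|v|^2+|w|^2\le-C\,v\cdot w$. In particular, $V_y$ is the graph of a linear map $-A(y)$ on some subspace $P_y$ of $\R^2$.

The $L^2$ vector fields with values in $P_y$ almost everywhere form a weakly closed subspace. It contains every $\nabla u$, hence every $\nabla\phi$. Therefore
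\begin{equation}\label{e:span}
\text{the vectors $\nabla u(y)$ span $\R^2$ for almost every $y$.}
\end{equation}
This defines $A$, and proves its uniqueness and its bounds.

Let $(u',J')$ be a limit point of another tame family. By the same reasoning, at almost every $y$ the inequality above holds on all of $(\nabla u'(y),J'(y))+V_y$. This set contains $(0,J'+A\nabla u')$, so $J'=-A\nabla u'$.

\smallskip\noindent\emph{Proof of (ii).}
By \eqref{e:limres}, we now have $u=\beta R_\beta\phi$, where $R_\beta$ is the resolvent in $L^2(\lambda\,dy)$ of the form $\int A\nabla f\cdot\nabla\tilde f$. Time reversal shows that $\int\tilde\phi(\eps X_0)\,\phi(\eps X_n)\,d\mu$ is symmetric in $\phi$ and $\tilde\phi$. Hence $R_\beta$ is self-adjoint, and the form is symmetric. In other words,
\[
\int(A_{12}-A_{21})\bigl(\partial_1f\,\partial_2\tilde f-\partial_2f\,\partial_1\tilde f\bigr)\,dy=0
\]
for all test functions. Choosing $f$ equal to $y_1$ or $y_2$ on the support of $\tilde f$ shows that $A_{12}-A_{21}$ is constant. It also follows that $R_\beta$ is the resolvent of $Y$, so that $u\in\CC_0(\R^2)$ and $\CL u=\beta(u-\phi)$.

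\smallskip\noindent\emph{Proof of (iii).}
We first check that $u^\eps\to u$ uniformly on the whole plane. These functions are non-negative and uniformly H\"older. Since $\mu$ is invariant and $Y$ is conservative,
\[
\eps^2\sum_i\mu(M_i)U_i\to\int\lambda\phi=\int\lambda u\;.
\]
So little mass lies outside a large disc, and $u^\eps$ is uniformly small there.

Up to an arbitrarily small error in total variation, our initial laws are mixtures of uniform measures on straight unstable segments with lengths bounded below. It is thus enough to start from standard pairs $\ell$ in $M_i$ with $|W|\ge\eps$ and $\eps q_i\to y$. Since $\ell_n(U)=\ell(U\circ T^n|\xi_n)$, the process
\begin{equation}\label{e:mart}
\ell_n(U)-\beta\eps^2\sum_{n_0\le k<n}\bigl(\ell_k(U)-\phi(\eps X_k)\bigr)\;,\qquad n\ge n_0\;,
\end{equation}
is a martingale under $\ell$ for the filtration $(\xi_n)$.

Fix $t>0$. By Theorem~\ref{t:std}(b), with probability $1-O(\eps)$ we have $|W_n|\ge\eps^4$ for all $n\le t\eps^{-2}$. On this event, Theorems~\ref{t:poincare} and~\ref{t:compact}(i) give
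\[
\max_{n_0\le n\le t\eps^{-2}}|\ell_n(U)-u(\eps X_n)|\le O\bigl(\eps^\alpha|\log\eps|^4\bigr)+\|u^\eps-u\|_\infty\to0\;.
\]
Hence $u(X^\eps(t))-\int_0^t\CL u(X^\eps(s))\,ds$ differs from the martingale \eqref{e:mart} by a term that tends to zero in $L^1$, uniformly on bounded time intervals.

The functions $u$ span a core for $\CL$, which is dense in $\CC_0(\R^2)$. By \cite[Theorems~3.9.1 and~3.9.4]{EK86}, the processes $X^\eps$ are tight in the Skorokhod space over the one-point compactification of $\R^2$. Every limit point solves the martingale problem for $\CL$, so it has the law of $Y$ by \cite[Theorem~4.4.1]{EK86}. As $Y$ has continuous paths in $\R^2$, the convergence takes place in $\CC([0,\infty),\R^2)$.
\end{proof}

\section{Uniqueness and characterisation of the limit}\label{s:unique}

It remains to identify $A$. We show that it depends locally on the configuration, and deduce from this that it is symmetric.

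Let $\Omega$ be a bounded Lipschitz domain or a strip, and put $\sigma=\min\{n\ge0:\eps X_n\notin\Omega\}$. By the Gaussian bounds, the exit time $\sigma_\Omega$ of $Y$ is almost surely finite. By the lower bound, the exterior cone condition and Blumenthal's zero-one law, it coincides with the exit time from $\bar\Omega$. So for $y\in\Omega$, the convergence in Theorem~\ref{t:conv}(iii) improves to
\begin{equation}\label{e:exit}
(X^\eps,\eps^2\sigma)\to(Y,\sigma_\Omega)\qquad\text{in law.}
\end{equation}

\begin{prop}\label{p:local}
Let two families of configurations have matrices $A$ and $\tilde A$ along the same sequence, and let $G$ be open. Suppose that they coincide on $K/\eps$ for every compact $K\subset G$ and all small $\eps$. Then $A=\tilde A$ almost everywhere in $G$.
\end{prop}

\begin{proof}
Let $\Omega$ be a disc with closure in $G$, and let $u$ be the limit of \eqref{e:res} for the first family. Consider
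\[
V=(1-z)\sum_{n<\sigma}z^n\phi(\eps X_n)+z^\sigma u(\eps X_\sigma)\;,
\]
where the last term is zero if $\sigma=\infty$. This is tame in $\Omega$ for both families, and the numbers $V_i$ and $\CJ_{ij}(V)$ are the same for both inside $\Omega/\eps$. By \eqref{e:exit} and Dynkin's formula, $V_i\to u(y)$ whenever $\eps q_i\to y\in\Omega$. Theorem~\ref{t:conv}(i) gives $A\nabla u=\tilde A\nabla u$ in $\Omega$, and we conclude by \eqref{e:span}.
\end{proof}

A constant antisymmetric part of $A$ would not affect the law of $Y$, but it would add a transverse current to Fick's law. We exclude it by creating an interface between the gas and its mirror image.

\begin{prop}\label{p:sym}
The matrix $A$ in Theorem~\ref{t:conv} is symmetric.
\end{prop}

\begin{proof}
Let $\Pi(y_1,y_2)=(-y_1,y_2)$, and let $\Gamma$ be the curve $y_1=-K(2+\sin(y_2/K))$ in microscopic coordinates. Define $\tilde\omega^\eps$ by using $\omega^\eps$ to the left of $\Gamma$ and $\Pi\omega^\eps$ to the right of $\Pi\Gamma$. In between, use a fixed $\Pi$-symmetric triangular array of discs with finite horizon. Discard all scatterers that come within distance $1$ of either curve.

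By scaling and compactness, every segment of length $K$ has a subsegment of length $c_0K$ at distance at least $c_0K$ from both curves, where $c_0>0$ is absolute. For $K$ large, this subsegment meets a scatterer that has been kept. So $\tilde\omega^\eps$ is admissible for a larger value of $L$.

Pass to a further subsequence, and let $\tilde A$ be the matrix of this family. Reflecting a tame family gives a tame family, so the uniqueness in Theorem~\ref{t:conv}(i) implies $\tilde A(\Pi y)=\Pi\tilde A(y)\Pi$. The antisymmetric part of $\tilde A$ is thus both constant and odd under $\Pi$, so it vanishes. By Proposition~\ref{p:local}, $A=\tilde A$ on $\{y_1<0\}$. Since the antisymmetric part of $A$ is constant, it vanishes everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:all}]
Take the subsequence of Theorem~\ref{t:conv}. In view of Proposition~\ref{p:sym}, only Fick's law remains to be proved. The function $U=F^\eps\circ\iota=g(\eps X_\sigma)1_{\sigma<\infty}$ is an itinerary function. It satisfies $s_i=0$ for $\eps q_i\in\Omega$, so it is tame in $\Omega$. Since $\iota(M_i\cap T^{-1}M_j)=M_i\cap TM_j$, the currents in \eqref{e:current} are exactly $\CJ_{ij}(U)$.

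If $\nu^\eps$ is located at $y\in\Omega$, so is its image under $\iota$. By \eqref{e:exit}, $\nu^\eps(F^\eps)$ converges to the expectation of $g(Y(\sigma_\Omega))$, which is the value at $y$ of the solution $u$ of the Dirichlet problem. In particular $u^\eps\to u$ in $\Omega$. By Theorem~\ref{t:compact} the currents $J^\eps$ are vaguely precompact, and by Theorem~\ref{t:conv}(i) their only limit point is $-A\nabla u$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:fick}]
Consider first the constant family $\omega_k$. Its density is $\lambda_k$. By \cite{BS81,BSC91} and periodicity, its limit process from any starting point is Brownian motion with covariance $\Sigma_k$. The process determines its Dirichlet form on $L^2(\lambda_k\,dy)$, which in turn determines a symmetric coefficient matrix. So the matrix of this family is $\frac12\lambda_k\Sigma_k$ along every subsequence.

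Now let $(\omega^\eps)$ be piecewise periodic, and let $(\lambda,A)$ be any pair given by Theorem~\ref{t:all}. Clearly $\lambda=\lambda_k$ on $G_k$, and Proposition~\ref{p:local} shows that $A=\frac12\lambda_k\Sigma_k$ there. The sets $G_k$ cover almost all of the plane, so \eqref{e:coef} holds almost everywhere. The limit is therefore the same for all subsequences, which proves both theorems.
\end{proof}

\end{document}
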